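\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Existence and non-uniqueness for dissipative heat equations and the dynamical $\Phi^4$ model with distributional initial values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article we study the equation $\partial_t u=\Delta u-|u|^{p-1}u$ on the torus, for every $p>1$ and in every dimension. We show that every distribution is the initial value of infinitely many global solutions which are classical at positive times. We also determine exactly in which Sobolev and H\"older spaces of negative order solutions are determined by their initial values. For $p=3$ this is the case in $H^s$ if and only if $s\ge-1/2$, and in $\C^s$ if and only if $s>-2/3$. In the remaining spaces uniqueness fails even for the initial value zero. We transfer the existence result and the threshold $-2/3$ to the dynamical $\Phi^4$ model in dimensions one, two, and three.
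\end{abstract}

\tableofcontents

\section{Introduction}

The heat equation with absorption,
\begin{equation}\label{eq:main}
\partial_t u=\Delta u-|u|^{p-1}u,\qquad p>1,
\end{equation}
has been studied for many classes of irregular initial values; see, e.g., \cite{BP,BF,MV,Ri,We}. Brezis \& Friedman~\cite{BF} proved that for $p\ge1+2/d$ no solution converges to a Dirac mass in the sense of measures as $t\searrow0$. Baras \& Pierre~\cite{BP} characterized the admissible measures, and Marcus \& V\'eron~\cite{MV} described the initial traces of positive solutions.

Less is known for distributions, which are the natural initial values in the theory of singular stochastic PDEs. For $p=3$, and likewise for the dynamical $\Phi^4_3$ model (see Hairer~\cite{Ha} and Mourrat \& Weber~\cite{MW3}), the solution theory requires an initial value in the H\"older--Besov space $\C^s$ with $s>-2/3$, although the scaling-critical exponent is $-1$. Chevyrev, Oh \& Wang~\cite{COW} proved norm inflation for the cubic heat equation for $s\le-2/3$. This rules out continuous dependence, but it decides neither whether solutions exist nor whether they are unique. Certain Gaussian initial values below this threshold can be handled by probabilistic arguments; see \cite{CM,GRZ,HLR}. To the best of our knowledge, existence and uniqueness for general initial values have remained open.

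In this work we answer both questions. Our first main result (Theorem~\ref{thm:main} below, together with Proposition~\ref{prop:unique}) treats \eqref{eq:main} in all Sobolev and H\"older spaces of negative order. Our second main result (Theorem~\ref{thm:phi4} below) treats the dynamical $\Phi^4$ model.

For a more detailed description, fix for the rest of this introduction $d\in\N$, $p\in(1,\infty)$, $r\in(1,\infty]$, and $s<0$. Let $W^{s,r}$ be the Besov space $B^s_{r,r}(\T^d)$, so that $W^{s,2}=H^s$ and $W^{s,\infty}=\C^s$. We consider solutions of \eqref{eq:main} which are classical on $(0,\infty)\times\T^d$, and we call $u_0$ the initial value of $u$ if $u(t)\to u_0$ in the sense of distributions as $t\searrow0$. Let
\begin{equation}\label{eq:sc}
\gamma_*=\min\Big\{\frac d2,\frac1{p-1}\Big\},\qquad
s_c=-\frac2p+2\gamma_*\max\Big\{\frac1r-\frac1p,0\Big\}.
\end{equation}
We call the pair $(s,r)$ \emph{rigid} if
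\begin{equation}\label{eq:rigid}
s>s_c\qquad\text{or}\qquad\big(s=s_c\ \text{ and }\ r\le p\big),
\end{equation}
and \emph{flexible} otherwise.

If $(s,r)$ is rigid, then each initial value has at most one solution which stays bounded in $W^{s,r}$ as $t\searrow0$ (Proposition~\ref{prop:unique}). This half is short and uses the $L^1$ method of \cite{BP,BF}. If $(s,r)$ is flexible, then the initial value places essentially no restriction on the solution. More precisely, let $u_0$ belong to the closure of $C(\T^d)$ in $W^{s,r}$, let $\bar u$ be \emph{any} solution which is continuous up to $t=0$, and let $\varepsilon>0$. Theorem~\ref{thm:main} provides a solution $u$ with
\begin{equation}\label{eq:intro}
\lim_{t\searrow0}\|u(t)-u_0\|_{W^{s,r}}=0
\qquad\text{and}\qquad
\sup_{t\ge\varepsilon}\|u(t)-\bar u(t)\|_{L^\infty}\le\varepsilon .
\end{equation}

We illustrate this with some special cases. Every distribution, for instance every sample of white noise, is the initial value of infinitely many global solutions. For $p\ge1+2/d$ the Dirac mass is attained in each space $W^{s,r}$, $r<\infty$, which contains it, so the mode of convergence in the theorem of Brezis \& Friedman is essential. For $p=3$ and every $d$ we obtain
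\begin{equation}
\begin{split}
\text{uniqueness holds in }C([0,\infty);H^s)&\iff s\ge-\tfrac12,\\
\text{uniqueness holds in }C([0,\infty);\C^s)&\iff s>-\tfrac23 .
\end{split}
\end{equation}
Uniqueness thus fails in scaling-subcritical spaces, for an equation which satisfies the comparison principle and contracts every $L^q$ distance. Theorem~\ref{thm:phi4} establishes the threshold $-2/3$, and the existence of infinitely many adapted solutions for every distribution $u_0$, for the renormalized equation
\begin{equation}\label{eq:phi4}
\partial_t\Phi=\Delta\Phi-\Phi-\Phi^3+\infty\cdot\Phi+\xi
\end{equation}
with space-time white noise $\xi$ and $d\le3$.

We emphasize that the initial value is understood as a limit. At most one solution with a given initial value has $|u|^p$ integrable up to $t=0$, and we do not propose a rule for selecting among the others.

The mechanism behind \eqref{eq:intro} is the transfer from high to low frequencies which underlies norm inflation; see Bourgain \& Pavlovi\'c~\cite{BoP} and \cite{COW}. The device of spreading this transfer over many widely separated frequencies also comes from these works. Christ~\cite{Ch} iterated such a transfer infinitely often to obtain non-uniqueness for the nonlinear Schr\"odinger equation. Coiculescu \& Palasek~\cite{CP} and Cheskidov, Dai \& Palasek~\cite{CDP} did so for the Navier--Stokes equations, with solutions that are smooth after the initial time. Our construction is a cascade of this kind. Its main step is Proposition~\ref{prop:steer}, which steers the equation between two arbitrary continuous functions by a perturbation that is small in $W^{s,r}$. The sharp exponent \eqref{eq:sc} is reached by concentrating the perturbation on a sparse lattice and controlling the error pointwise (Lemma~\ref{lem:perturb}).

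\subsection{Notation}

We equip $\T^d=(\R/2\pi\Z)^d$ with its Haar probability measure and write $\|\cdot\|_r$ for the norm of $L^r(\T^d)$. All functions and distributions are real, and $\D'$ is the space of distributions on $\T^d$. We write $P_t=e^{t\Delta}$ for the heat semigroup on $\T^d$ or on $\R^d$, and $\langle y\rangle=1+|y|$. For $s<0$ and $r\in(1,\infty]$ we use on $W^{s,r}=B^s_{r,r}(\T^d)$ the equivalent norm (see, e.g., \cite{Tr})
\begin{equation}
\|v\|_{s,r}=\big\|t^{-s/2}\|P_tv\|_r\big\|_{L^r((0,1),\mathrm{d}t/t)} .
\end{equation}
It has three properties which we use without further mention: $P_t$ is a contraction, $\|v\|_{s,r}\le C\|v\|_\infty$, and $|v|\le w$ implies $\|v\|_{s,r}\le\|w\|_{s,r}$.

We denote by $\mathring W^{s,r}$ the closure of $C(\T^d)$ in $W^{s,r}$. It equals $W^{s,r}$ if $r<\infty$, and every distribution belongs to $\mathring W^{s,\infty}$ for all sufficiently negative $s$. For $\alpha\in\R$ we write $\C^\alpha=B^\alpha_{\infty,\infty}(\T^d)$. The constants $c,C>0$ may change from line to line.

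\section{Heat equations with absorption and distributional initial values}

\subsection{Setting}\label{sec:setting}

The following objects are fixed in this section. Let $d\in\N$, $p\in(1,\infty)$, $r\in(1,\infty]$, and $s<0$, and let $\gamma_*$ and $s_c$ be given by \eqref{eq:sc}. Let $F(y)=|y|^{p-1}y$. This function is increasing and continuously differentiable, and $F(xy)=F(x)F(y)$.

A \emph{solution} on an interval $J$ is a continuous map $u\colon J\to C(\T^d)$ such that
\begin{equation}\label{eq:mild}
u(t)=P_{t-t_0}u(t_0)-\int_{t_0}^tP_{t-\sigma}F(u(\sigma))\dd\sigma
\end{equation}
for all $t_0\le t$ in $J$. By Schauder estimates, solutions are classical in the interior of $J$. For $a\in C(\T^d)$ let $S_ta$, $t\ge0$, be the unique solution on $[0,\infty)$ with $S_0a=a$.

We recall the maximum principle and Kato's inequality in the following form. If $q\ge0$ and $f$ are continuous and $\partial_ty-\Delta y+qy=f$, then
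\begin{align}
|y(t)|&\le\|y(0)\|_\infty+\int_0^tP_{t-\sigma}|f(\sigma)|\dd\sigma,\label{eq:max}\\
\|y(t)\|_1+\int_0^t\|q(\sigma)y(\sigma)\|_1\dd\sigma&\le\|y(0)\|_1+\int_0^t\|f(\sigma)\|_1\dd\sigma.\label{eq:kato}
\end{align}
In particular, $S_t$ is a contraction for $\|\cdot\|_\infty$ and for $\|\cdot\|_1$.

\subsection{A pointwise perturbation estimate}

The next lemma compares a solution with its first Picard iterate. It requires no smallness of the perturbation $w$.

\begin{lemma}[Perturbation estimate]\label{lem:perturb}
In the setting of Section~\ref{sec:setting}, let $a,w\in C(\T^d)$ and put
\begin{gather*}
u(t)=S_t(a+w),\qquad z(t)=P_tw,\qquad m(t)=\int_0^tP_{t-\sigma}|z(\sigma)|^p\dd\sigma,\\
e(t)=u(t)-z(t)-P_ta+\int_0^tP_{t-\sigma}F(z(\sigma))\dd\sigma .
\end{gather*}
Then, for all $t\ge0$,
\begin{enumerate}[(i)]
\item $|u(t)-z(t)|\le\|a\|_\infty+m(t)$,
\item $\int_0^t\|u(\sigma)\|_p^p\dd\sigma\le\|a\|_1+2\int_0^t\|z(\sigma)\|_p^p\dd\sigma$, and
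\item for every $\eta>0$, with a constant $C_\eta$ depending only on $\eta$ and $p$,
\[
|e(t)|\le\Big(\eta+C_\eta\int_0^t\|m(\sigma)\|_\infty^{p-1}\dd\sigma\Big)m(t)+C_\eta t\|a\|_\infty^p .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y=u-z$ and $q=\int_0^1F'(z+\theta y)\dd\theta\ge0$. Then $qy=F(u)-F(z)$ and
\[
\partial_ty-\Delta y+qy=-F(z),\qquad y(0)=a.
\]
Hence (i) follows from \eqref{eq:max} and (ii) from \eqref{eq:kato}. Next,
\[
e(t)=-\int_0^tP_{t-\sigma}\big[F(z+y)-F(z)\big](\sigma)\dd\sigma .
\]
By Young's inequality and (i),
\[
|F(z+y)-F(z)|\le\eta|z|^p+C_\eta\big(m^p+\|a\|_\infty^p\big).
\]
Since $P_{t-\sigma}m(\sigma)\le m(t)$, we have $P_{t-\sigma}\big(m(\sigma)^p\big)\le\|m(\sigma)\|_\infty^{p-1}m(t)$. Integrating in $\sigma$ gives (iii).
\end{proof}

\subsection{Uniqueness in the rigid range}

\begin{prop}[Uniqueness]\label{prop:unique}
In the setting of Section~\ref{sec:setting}, let $u_0\in\D'$. Then
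\begin{enumerate}[(i)]
\item at most one solution on $(0,\infty)$ with initial value $u_0$ belongs to $L^p((0,1)\times\T^d)$, and
\item if $(s,r)$ is rigid, at most one solution on $(0,\infty)$ with initial value $u_0$ satisfies $\sup_{t\in(0,1]}\|u(t)\|_{s,r}<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
If $u\in L^p((0,1)\times\T^d)$, we can let $t_0\searrow0$ in \eqref{eq:mild}. This gives
\[
\|u(t)-P_tu_0\|_1\le\int_0^t\|u(\sigma)\|_p^p\dd\sigma\to0\qquad(t\searrow0).
\]
The difference of two such solutions therefore tends to zero in $L^1$ as $t\searrow0$. It vanishes by the $L^1$ contraction, which proves (i).

For (ii) we first note that rigidity implies the continuous embedding
\begin{equation}\label{eq:embed}
W^{s,r}\subseteq L^1+W^{-2/p,p}.
\end{equation}
For $r\ge p$ this is H\"older's inequality. For $r<p$ and $\gamma_*=d/2$ it is the Sobolev embedding, because $s_c-d(1/r-1/p)=-2/p$. For $r<p$ and $\gamma_*=1/(p-1)$, define $\theta\in(0,1)$ by $1/r=1-\theta+\theta/p$. Then $s_c=-2\theta/p$, and \eqref{eq:embed} follows from $B^0_{1,1}\subseteq L^1$ and the interpolation identity $B^{s_c}_{r,r}=(B^0_{1,1},B^{-2/p}_{p,p})_{\theta,r}$; see \cite[Theorem~6.4.5]{BL}.

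Now let $u$ be bounded in $W^{s,r}$ on $(0,1]$, and let $t_0\in(0,1)$. By \eqref{eq:embed} we can write $u(t_0)=a+w$ with $\|a\|_1+\|w\|_{-2/p,p}\le C$, where $C$ does not depend on $t_0$. After replacing $w$ by $P_\delta w$ and $a$ by $u(t_0)-P_\delta w$ for a small $\delta>0$, we may assume that $a$ and $w$ are continuous. Lemma~\ref{lem:perturb}(ii) yields
\[
\int_{t_0}^{t_0+1}\|u(t)\|_p^p\dd t\le\|a\|_1+2\|w\|_{-2/p,p}^p\le C .
\]
Letting $t_0\searrow0$, we see that (ii) follows from (i).
\end{proof}

\subsection{Oscillating profiles}

Let $\mathcal S_0$ be the space of Schwartz functions on $\R^d$ whose Fourier transform has compact support in $\R^d\setminus\{0\}$. Every $\psi\in\mathcal S_0$ satisfies
\begin{equation}\label{eq:decay}
|P_t\psi(y)|\le C_Ne^{-ct}\langle y\rangle^{-N},\qquad t\ge0,\ y\in\R^d,\ N\in\N .
\end{equation}
We need profiles without low frequencies on which the nonlinearity produces a non-zero mean. Item~(i) of the next lemma will be used for $r\le p$, and item~(ii) for $r>p$.

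\begin{lemma}[Profiles]\label{lem:profile}
In the setting of Section~\ref{sec:setting},
\begin{enumerate}[(i)]
\item there is a $\psi\in\mathcal S_0$ with $(2\pi)^{-d}\int_0^\infty\int_{\R^d}F(P_t\psi)\dd y\dd t=-1$, and
\item if $r>p$, there is a $C_0<\infty$ such that for every $\delta>0$ some trigonometric polynomial $W$ with mean zero satisfies
\begin{gather*}
\int_0^\infty\!\!\int_{\T^d}F(P_tW)\dd x\dd t=-1,\qquad\int_0^\infty\|P_tW\|_p^p\dd t\le C_0,\\
\big\|t^{1/p}\|P_tW\|_q\big\|_{L^q((0,\infty),\mathrm{d}t/t)}\le\delta\qquad\text{for }q\in\{r,\infty\}.
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
The integral in (i) is odd and $p$-homogeneous in $\psi$, so it suffices to show that it does not vanish identically. Suppose that it does, and differentiate it at some $\psi\in\mathcal S_0\setminus\{0\}$. We find that
\[
H=\int_0^\infty P_t|P_t\psi|^{p-1}\dd t
\]
is orthogonal to $\mathcal S_0$. By \eqref{eq:decay}, $H$ is integrable. Its Fourier transform is thus continuous and vanishes outside the origin, so $H=0$. This contradicts $H>0$ and proves (i).

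For (ii) let $I(W)=\int_0^\infty\int_{\T^d}F(P_tW)\dd x\dd t$. The derivative of $I$ at $\cos x_1$ in the direction $\cos2x_1$ equals
\[
\frac p{p+3}\int_{\T^d}|\cos x_1|^{p-1}\cos2x_1\dd x=\frac{p(p-1)}{(p+3)(p+1)}\int_{\T^d}|\cos x_1|^{p-1}\dd x>0 .
\]
By oddness and homogeneity, there is a trigonometric polynomial $W_0$ with mean zero and $I(W_0)=-1$. Put $g(t,x)=t^{1/p}P_tW_0(x)$. For integers $n,K\ge2$ let $W=n^{-1/p}\sum_{j=1}^nK^{2j/p}W_0(K^j\cdot)$, so that
\begin{equation}\label{eq:sum}
t^{1/p}P_tW(x)=n^{-1/p}\sum_{j=1}^ng(K^{2j}t,K^jx).
\end{equation}
Let $\mathcal L^q=L^q((0,\infty)\times\T^d,t^{-1}\dd t\dd x)$. The substitutions in \eqref{eq:sum} preserve the underlying measure, and $I(W)$ is the integral of $F(t^{1/p}P_tW)$ with respect to this measure. Since $|g(t,x)|\le Ct^{1/p}e^{-t}$, the truncations $g\mathbf 1_{\{1/K\le t<K\}}$ converge to $g$ as $K\to\infty$ in every $\mathcal L^q$, $q\in[p,\infty]$. With these truncations in place of $g$, the summands in \eqref{eq:sum} have disjoint supports. For fixed $n$ and $K\to\infty$ we conclude that
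\[
I(W)\to-1,\qquad\|t^{1/p}P_tW\|_{\mathcal L^q}\to n^{1/q-1/p}\|g\|_{\mathcal L^q},\qquad q\in[p,\infty].
\]
We choose $n$ large, then $K$ large, and multiply $W$ by a factor close to one. This gives (ii) with $C_0=\|g\|_{\mathcal L^p}^p+1$.
\end{proof}

\subsection{Steering by weakly small perturbations of the initial value}

\begin{prop}[Steering]\label{prop:steer}
In the setting of Section~\ref{sec:setting}, let $(s,r)$ be flexible. There is a $C_0<\infty$ with the following property. For all $a,b\in C(\T^d)$ and $\varepsilon>0$ there are $\tilde a\in C(\T^d)$ and $\tau\in(0,\varepsilon]$ such that
\begin{enumerate}[(i)]
\item $\|\tilde a-a\|_{s,r}\le\varepsilon$,
\item $\|S_\tau\tilde a-b\|_\infty\le\varepsilon$,
\item $\sup_{t\in[0,\tau]}\|S_t\tilde a-a\|_{s,r}\le C_0\|b-a\|_{s,r}+\varepsilon$, and
\item if $r>p$, then $\sup_{t\in[0,\tau]}t^{1/p}\|S_t\tilde a\|_\infty\le\varepsilon$.
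\end{enumerate}
\end{prop}

\begin{proof}
The functions $F(A)$, $A\in C^\infty(\T^d)$, are dense in $C(\T^d)$. We may therefore assume that $b=a+F(A)$ with a smooth $A$. We use a parameter $\ell\in\N$, and all limits in this proof refer to $\ell\to\infty$. The constants $c,C$ may depend on $a$, $A$, and $\varepsilon$, but not on $\ell$.

\emph{Step 1: The perturbation.} We choose $\gamma\in[0,\gamma_*)$, $\psi\in\mathcal S_0$, and $C_0$ as follows. If $r\le p$, then $s<s_c$, and we fix $\gamma\in(0,\gamma_*)$ with
\begin{equation}\label{eq:gamma}
s<-\tfrac2p+2\gamma\big(\tfrac1r-\tfrac1p\big).
\end{equation}
In this case we take $\psi$ from Lemma~\ref{lem:profile}(i) and put $C_0=(2\pi)^{-d}\int_0^\infty\int_{\R^d}|P_t\psi|^p\dd y\dd t$.

If $r>p$, then $s\le-2/p$, and we put $\gamma=0$. We take $C_0$ and $W$ from Lemma~\ref{lem:profile}(ii), with $\delta\|A\|_\infty<\varepsilon$. We put $\psi=\chi W$, where $\chi$ is a Schwartz function with Fourier support in the ball of radius $1/2$ and $\sum_{j\in\Z^d}\chi(\cdot-2\pi j)=1$.

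In both cases $C_0$ is independent of $a,b,\varepsilon$. Since $\gamma(p-1)<1$, we also have in both cases
\begin{equation}\label{eq:gamma2}
s<-2\gamma\big(1-\tfrac1r\big).
\end{equation}
Define
\[
L=\ell^{2\gamma/(d-2\gamma)},\qquad\lambda=L\ell,\qquad h=(\lambda^2L^d)^{1/p},\qquad\tau=\ell^{-1/(d+1)},
\]
and note that $L\ge1$ and $L^d=\lambda^{2\gamma}$. With $x_j=2\pi j/\ell$, $j\in\Z^d$, let
\begin{gather*}
z(t,x)=h\sum_jA(x_j)(P_{\lambda^2t}\psi)(\lambda(x-x_j)),\qquad
\omega(t,x)=h\sum_j(P_{\lambda^2t}\psi)(\lambda(x-x_j)),\\
\Sigma(x)=\sum_j\langle\lambda(x-x_j)\rangle^{-d-1},\qquad\rho=L^d\Sigma .
\end{gather*}
These are functions on $\T^d$, and $z(t)=P_tz(0)$. The last three have period $2\pi/\ell$ in each coordinate. We put $\tilde a=a+z(0)$ and use the notation $u,m,e$ of Lemma~\ref{lem:perturb} with $w=z(0)$.

\emph{Step 2: Size of the perturbation.} We have $\|\Sigma\|_\infty\le C$ and $\|\Sigma\|_1\le CL^{-d}$. By \eqref{eq:decay} with $N=d+2$ and the Lipschitz continuity of $A$,
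\begin{equation}\label{eq:zbound}
|z(t)|+|\omega(t)|+\lambda|z(t)-A\omega(t)|\le Che^{-c\lambda^2t}\Sigma .
\end{equation}
If $r\le p$, this and \eqref{eq:gamma} give
\[
\|z(0)\|_{s,r}\le C\lambda^shL^{-d/r}=C\lambda^{s+2/p-2\gamma(1/r-1/p)}\to0 .
\]
If $r>p$, then $L=1$ and $\omega(t,x)=\lambda^{2/p}(P_{\lambda^2t}W)(\lambda x)$. Hence \eqref{eq:zbound} gives
\begin{equation}\label{eq:zsmall}
\|z(0)\|_{-2/p,q}\le\delta\|A\|_\infty+C\lambda^{-1},\qquad q\in\{r,\infty\}.
\end{equation}
In both cases $\limsup\|z(0)\|_{s,r}<\varepsilon$, so (i) holds for large $\ell$.

\emph{Step 3: The first Picard iterate.} Since $\Sigma^p\le C\Sigma$, estimate \eqref{eq:zbound} implies
\begin{equation}\label{eq:Fbound}
|z(t)|^p+|\omega(t)|^p+\lambda\big|F(z(t))-F(A)F(\omega(t))\big|\le Ck(t)\rho,\qquad k(t)=\lambda^2e^{-c\lambda^2t}.
\end{equation}
The function $\rho$ satisfies $\|\rho\|_1\le C$ and $\|\rho\|_\infty\le CL^d$. The heat kernel bound on the torus of side $2\pi/\ell$ therefore shows that
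\begin{equation}\label{eq:rho1}
\|P_t\rho\|_\infty\le C\min\big\{L^d,\,1+(\ell^2t)^{-d/2}\big\}.
\end{equation}
As $L^d=\lambda^{2\gamma}$, $(\ell^2t)^{-d/2}=\lambda^{2\gamma}(\lambda^2t)^{-d/2}$, and $\gamma<d/2$, we obtain for $t\in(0,1]$
\begin{equation}\label{eq:rho2}
\|P_t\rho\|_\infty\le C(t+\lambda^{-2})^{-\gamma},\qquad\|P_t\rho\|_r\le Ct^{-\gamma(1-1/r)} .
\end{equation}
In particular, $\|\rho\|_{s,r}\le C$ by \eqref{eq:gamma2}.

Let $\mu(t)=\int_{\T^d}F(\omega(t,x))\dd x$. Then $|\mu(t)|\le Ck(t)$ and
\begin{equation}\label{eq:mu}
\int_0^\infty\mu(t)\dd t\to-1,\qquad\limsup\int_0^\infty|\mu(t)|\dd t\le C_0 .
\end{equation}
For $r>p$ this is immediate from the choice of $W$. For $r\le p$ we have $L\to\infty$ and
\[
\lambda^{-2}\mu(\lambda^{-2}t)=(2\pi)^{-d}\int_{[-\pi L,\pi L]^d}F\Big(\sum_jP_t\psi(y-2\pi Lj)\Big)\dd y .
\]
On the domain of integration the sum is bounded by $Ce^{-ct}\langle y\rangle^{-d-1}$ and converges pointwise to $P_t\psi(y)$. So \eqref{eq:mu} follows by dominated convergence.

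Next let $g(\sigma)=F(z(\sigma))-\mu(\sigma)F(A)$. The function $F(\omega(\sigma))-\mu(\sigma)$ has $L^1$ norm at most $Ck(\sigma)$ and mean zero on each period cell. As $F(A)$ is Lipschitz and $\lambda\ge\ell$, this and \eqref{eq:Fbound} give
\[
\Big|\int_{\T^d}\varphi\,g(\sigma)\dd x\Big|\le C\ell^{-1}k(\sigma)\|\varphi\|_{C^1},\qquad\varphi\in C^1(\T^d).
\]
We apply this to the heat kernel. We also apply \eqref{eq:rho2} to the bound $|g(\sigma)|\le Ck(\sigma)(\rho+1)$. For $t\in(0,1]$ the results are
\begin{equation}\label{eq:g}
\|P_tg(\sigma)\|_\infty\le Ck(\sigma)\ell^{-1}t^{-(d+1)/2},\qquad\|P_tg(\sigma)\|_r\le Ck(\sigma)t^{-\gamma(1-1/r)} .
\end{equation}
Using the first bound for $t\ge\tau$, and the second together with \eqref{eq:gamma2} for $t\le\tau$, we get $\int_0^\infty\|g(\sigma)\|_{s,r}\dd\sigma\to0$. With \eqref{eq:mu} this proves
\begin{equation}\label{eq:weak}
\limsup\int_0^\infty\|F(z(\sigma))\|_{s,r}\dd\sigma\le C_0\|F(A)\|_{s,r}.
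\end{equation}
Moreover,
\begin{equation}\label{eq:strong}
\Big\|\int_0^\tau P_{\tau-\sigma}F(z(\sigma))\dd\sigma+F(A)\Big\|_\infty\to0 .
\end{equation}
Indeed, $\lambda^2\tau\ge\lambda$, so by \eqref{eq:Fbound} the times $\sigma\ge\tau/2$ contribute at most $CL^de^{-c\lambda}\to0$. For $\sigma\le\tau/2$, the term $g(\sigma)$ contributes at most $C\ell^{-1/2}$ by \eqref{eq:g}. The contribution of $\mu(\sigma)F(A)$ converges uniformly to $-F(A)$, by \eqref{eq:mu}, $|\mu|\le Ck$, and $\tau\to0$.

\emph{Step 4: The remainder.} For $\sigma\le t$ we have $t+\lambda^{-2}\le(1+\lambda^2\sigma)(t-\sigma+\lambda^{-2})$. Hence \eqref{eq:Fbound} and \eqref{eq:rho2} yield, for $t\in(0,1]$,
\begin{equation}\label{eq:m}
\|m(t)\|_\infty\le C\int_0^tk(\sigma)(t-\sigma+\lambda^{-2})^{-\gamma}\dd\sigma\le Ct^{-\gamma},\qquad\|m(t)\|_{s,r}\le C\|\rho\|_{s,r}\le C .
\end{equation}
Splitting the integral at $\tau/2$ as above, and using \eqref{eq:rho1} and $\ell^2\tau\to\infty$, we also find $\|m(\tau)\|_\infty\le C$. Because $\gamma(p-1)<1$, estimate \eqref{eq:m} gives $\int_0^\tau\|m(\sigma)\|_\infty^{p-1}\dd\sigma\to0$. Since $\eta$ in Lemma~\ref{lem:perturb}(iii) is arbitrary, we conclude that
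\begin{equation}\label{eq:e}
\|e(\tau)\|_\infty\to0,\qquad\sup_{t\in[0,\tau]}\|e(t)\|_{s,r}\to0 .
\end{equation}

Finally, recall that
\[
S_t\tilde a=P_ta+z(t)-\int_0^tP_{t-\sigma}F(z(\sigma))\dd\sigma+e(t).
\]
Here $\sup_{t\le\tau}\|P_ta-a\|_\infty\to0$, $\|z(\tau)\|_\infty\to0$, and $\|z(t)\|_{s,r}\le\|z(0)\|_{s,r}$. For large $\ell$, item (ii) thus follows from \eqref{eq:strong} and \eqref{eq:e}, and item (iii) from Step~2, \eqref{eq:weak}, and \eqref{eq:e}. If $r>p$, then $\gamma=0$, and Lemma~\ref{lem:perturb}(i) and \eqref{eq:m} give $\|S_t\tilde a-z(t)\|_\infty\le C$ for $t\le1$. Together with \eqref{eq:zsmall} this proves (iv) for large $\ell$.
\end{proof}

\subsection{Existence and non-uniqueness in the flexible range}

We now apply Proposition~\ref{prop:steer} infinitely often, going backward in time.

\begin{theorem}\label{thm:main}
In the setting of Section~\ref{sec:setting}, let $(s,r)$ be flexible and let $u_0\in\mathring W^{s,r}$, $b\in C(\T^d)$, $\varepsilon>0$. Then there is a solution $u$ on $(0,\infty)$ such that
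\begin{enumerate}[(i)]
\item $\lim_{t\searrow0}\|u(t)-u_0\|_{s,r}=0$,
\item $\sup_{t\ge\varepsilon}\|u(t)-S_tb\|_\infty\le\varepsilon$, and
\item if $r>p$, then $\lim_{t\searrow0}t^{1/p}\|u(t)\|_\infty=0$.
\end{enumerate}
In particular, infinitely many solutions on $(0,\infty)$ satisfy (i) and (iii).
\end{theorem}

\begin{proof}
Fix $a_n\in C(\T^d)$, $n\in\N$, with $\|a_n-u_0\|_{s,r}\to0$. Put $b_0=b$, and choose $\varepsilon_1\in(0,\varepsilon/4]$ such that $\|S_tb-b\|_\infty\le\varepsilon/2$ for $t\le2\varepsilon_1$. Given $b_{n-1}$ and $\varepsilon_n$, apply Proposition~\ref{prop:steer} to $(a_n,b_{n-1},\varepsilon_n)$. Call the resulting function $b_n$ and the resulting time $\tau_n$. Then choose $\varepsilon_{n+1}\in(0,\varepsilon_n/2]$ with
\begin{equation}\label{eq:next}
(2\varepsilon_{n+1})^{1/p}\|b_n\|_\infty\le\varepsilon_n .
\end{equation}
For $n\ge0$ let
\[
t_n=\sum_{j>n}\tau_j\le2\varepsilon_{n+1},\qquad v_n(t)=S_{t-t_n}b_n\quad(t\ge t_n).
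\]
By Proposition~\ref{prop:steer}(ii),
\[
\|v_n(t_{n-1})-v_{n-1}(t_{n-1})\|_\infty=\|S_{\tau_n}b_n-b_{n-1}\|_\infty\le\varepsilon_n ,
\]
and by contraction the same bound holds at all later times. Consequently $v_n$ converges, uniformly on $[t,\infty)\times\T^d$ for every $t>0$, to a solution $u$ on $(0,\infty)$ with
\begin{equation}\label{eq:tail}
\sup_{t\ge t_n}\|u(t)-v_n(t)\|_\infty\le2\varepsilon_{n+1}.
\end{equation}
The case $n=0$ and the bound $\|v_0(t)-S_tb\|_\infty\le\|b-S_{t_0}b\|_\infty\le\varepsilon/2$ prove (ii).

Let $n\ge2$ and $t\in[t_n,t_{n-1}]$. By \eqref{eq:tail} and items (iii) and (i) of Proposition~\ref{prop:steer},
\[
\|u(t)-a_n\|_{s,r}\le C\varepsilon_n+C_0\|b_{n-1}-a_n\|_{s,r}\le C\varepsilon_{n-1}+C_0\|a_{n-1}-a_n\|_{s,r}.
\]
The right-hand side tends to zero, which proves (i). If $r>p$, then Proposition~\ref{prop:steer}(iv), the bound $\|v_n(t)\|_\infty\le\|b_n\|_\infty$, and \eqref{eq:next} give
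\[
t^{1/p}\|v_n(t)\|_\infty\le(t-t_n)^{1/p}\|v_n(t)\|_\infty+t_n^{1/p}\|b_n\|_\infty\le2\varepsilon_n .
\]
This and \eqref{eq:tail} prove (iii).

For the last assertion take the constant functions $b=j$, $j\in\N$. The numbers $S_1j$ are strictly increasing in $j$. Choosing $\varepsilon=\varepsilon(j)\le1$ small enough therefore yields solutions which are pairwise different at time one.
\end{proof}

\section{The dynamical \texorpdfstring{$\Phi^4$}{Phi4} model with distributional initial values}

For $p=3$ and $r=\infty$, the solutions in Theorem~\ref{thm:main} are of size $o(t^{-1/3})$, however rough their initial value is. In this section we use this bound to solve \eqref{eq:phi4} as a perturbation of \eqref{eq:main}.

\subsection{Setting}\label{sec:setting2}

Let $d\in\{1,2,3\}$, $p=3$, $\kappa=1/100$, and $\alpha=1+2\kappa$. We use the following known description of the renormalized equation \eqref{eq:phi4}. There are processes $G>0$, $B$, $Z_0$, $Z_1$, $Z_2$, and $\Psi$, adapted to the noise, such that almost surely, for every $T>0$,
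\begin{equation}\label{eq:coeff}
\begin{gathered}
\log G\in C([0,T];\C^{1-\kappa})\cap C^{2/5}([0,T];L^\infty),\qquad B\in C([0,T];\C^{-\kappa})^d,\\
Z_0,Z_1,Z_2,\Psi\in C([0,T];\C^{-1/2-\kappa}),
\end{gathered}
\end{equation}
and such that the substitution $\Phi=\Psi+Gv$ turns \eqref{eq:phi4} into
\begin{equation}\label{eq:v}
\partial_tv=\Delta v+B\cdot\nabla v-G^2v^3+Z_2v^2+Z_1v+Z_0 .
\end{equation}
Moreover, solutions of \eqref{eq:v} do not explode. For $d\le2$ one takes $G=1$, $B=0$, and the stationary solution of the linear equation as $\Psi$; see Da Prato \& Debussche~\cite{DD} and Mourrat \& Weber~\cite{MW2}. For $d=3$ this is the transformation of Jagannath \& Perkowski~\cite{JP}; see also \cite{MW3} for non-explosion. There $\log G$ solves a linear heat equation with right-hand side in $C([0,T];\C^{-1-\kappa})$, and its time regularity in \eqref{eq:coeff} follows by interpolation.

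A \emph{solution} of \eqref{eq:v} on an interval $J$ is a function $v\in C(J;\C^\alpha)$ which satisfies the mild form of \eqref{eq:v} between any two times in $J$. We then call $\Psi+Gv$ a solution of \eqref{eq:phi4}. From any time in $J$ onward, it coincides with the usual solution started from its current value.

We use the standard estimates (see, e.g., \cite{BCD}), valid for $t\in(0,1]$,
\begin{equation}\label{eq:standard}
\begin{aligned}
\|P_tf\|_{\C^{\beta'}}&\le Ct^{(\beta-\beta')/2}\|f\|_{\C^\beta}&&(\beta\le\beta'),\\
\|P_tf\|_\infty&\le Ct^{\beta/2}\|f\|_{\C^\beta}&&(\beta<0),\\
\|fg\|_{\C^\beta}&\le C\|f\|_{\C^\beta}\|g\|_{\C^{\beta'}}&&(\beta<0<\beta+\beta').
\end{aligned}
\end{equation}

\subsection{Perturbations of a singular deterministic solution}

The next lemma is a fixed point argument in time-weighted norms, as in Weissler~\cite{We}; cf.\ Andersson, Jentzen \& Kurniawan~\cite{AJK} for such arguments with coefficients that are singular at the initial time.

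\begin{lemma}[Local solutions]\label{lem:local}
In the setting of Section~\ref{sec:setting2}, fix coefficients satisfying \eqref{eq:coeff} and put $E(t)=P_t(1/G(0))$. Let $\theta\in[\frac3{10},\frac13)$ and $K\ge1$, and let $U$ be a solution of \eqref{eq:main} on $(0,\infty)$ with $\|U(t)\|_\infty\le Kt^{-1/3}$ for $t\in(0,1]$. There are $\tau\in(0,1]$ and $C<\infty$, depending only on $\theta$, $K$, and a bound for the norms in \eqref{eq:coeff} with $T=1$, such that the following holds.
\begin{enumerate}[(i)]
\item For every $R_0$ with $\|R_0\|_{\C^{-2\theta}}\le K$ there is a unique $R$ such that $EU+R$ solves \eqref{eq:v} on $(0,\tau]$, $R(t)\to R_0$ in $\D'$ as $t\searrow0$, and
\[
\|R\|_*:=\sup_{t\in(0,\tau]}t^\theta\big(\|R(t)\|_\infty+t^{\alpha/2}\|R(t)\|_{\C^\alpha}\big)<\infty .
\]
\item We have $\lim_{t\searrow0}\|R(t)-P_tR_0\|_{\C^{-1/2-\kappa}}=0$.
\item If $R'$ corresponds to $R_0'$, then $\|R-R'\|_*\le C\|R_0-R_0'\|_{\C^{-2\theta}}$.
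\end{enumerate}
\end{lemma}

\begin{proof}
Let $t\in(0,1]$. From \eqref{eq:mild} with $t_0=t/2$ we get
\[
\|U(t)\|_{\C^\alpha}\le Ct^{-1/3-\alpha/2},\qquad\|\nabla U(t)\|_\infty\le Ct^{-5/6}.
\]
From \eqref{eq:coeff} we get
\begin{equation}\label{eq:E}
\begin{gathered}
C^{-1}\le E(t)\le C,\qquad\|E(t)\|_{\C^\alpha}\le Ct^{-\alpha/2},\qquad\|\nabla E(t)\|_\infty\le Ct^{-\kappa/2},\\
\|G(t)E(t)-1\|_\infty\le Ct^{2/5}.
\end{gathered}
\end{equation}
Put $V=EU$. Then $(\partial_t-\Delta)V=-EU^3-2\nabla E\cdot\nabla U$. Hence $v=V+R$ solves \eqref{eq:v} if and only if $(\partial_t-\Delta)R=\mathcal N(R)$ in the mild sense, where
\begin{align*}
\mathcal N(R)={}&(1-G^2E^2)EU^3+2\nabla E\cdot\nabla U-G^2(v^3-V^3)\\
&+B\cdot\nabla v+(Z_2v^2+Z_1v+Z_0).
\end{align*}
Suppose that $\|R\|_*\le M$. Then $\|v(t)\|_\infty\le C_Mt^{-1/3}$ and, by interpolation, $\|v(t)\|_{\C^\beta}\le C_Mt^{-1/3-\beta/2}$ for $\beta\in\{\frac12+2\kappa,\alpha\}$. By \eqref{eq:standard} and \eqref{eq:E}, the five summands of $\mathcal N(R)(t)$ are bounded in $\C^{-1/2-\kappa}$ by $C_M$ times
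\[
t^{-3/5},\qquad t^{-5/6-\kappa/2},\qquad t^{-2/3-\theta},\qquad t^{-5/6-\kappa},\qquad t^{-11/12-\kappa},
\]
respectively. The third of these is the largest, and it is integrable. The same estimates apply to differences, so
\begin{equation}\label{eq:N}
\begin{split}
\|\mathcal N(R)(t)\|_{\C^{-1/2-\kappa}}&\le C_Mt^{-2/3-\theta},\\
\|\mathcal N(R)(t)-\mathcal N(R')(t)\|_{\C^{-1/2-\kappa}}&\le C_Mt^{-2/3-\theta}\|R-R'\|_*
\end{split}
\end{equation}
whenever $\|R\|_*,\|R'\|_*\le M$. The conditions in (i) are thus equivalent to $\|R\|_*<\infty$ and
\begin{equation}\label{eq:fix}
R(t)=P_tR_0+\int_0^tP_{t-\sigma}\mathcal N(R)(\sigma)\dd\sigma .
\end{equation}
Since $\alpha+\frac12+\kappa<2$, the estimates \eqref{eq:standard} give $\|P_\cdot R_0\|_*\le C\|R_0\|_{\C^{-2\theta}}$ and
\[
\Big\|\int_0^\cdot P_{\cdot-\sigma}f(\sigma)\dd\sigma\Big\|_*\le C\tau^{1/12-\kappa/2}\sup_{t\in(0,\tau]}t^{2/3+\theta}\|f(t)\|_{\C^{-1/2-\kappa}} .
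\]
Take $M=CK+1$. For small $\tau$, the right-hand side of \eqref{eq:fix} maps the ball $\{R\in C((0,\tau];\C^\alpha)\colon\|R\|_*\le M\}$ into itself, with Lipschitz constant $1/2$. This proves existence and (iii), and (ii) follows from \eqref{eq:N}.

Two solutions of \eqref{eq:fix} with finite norm agree near $t=0$, by the same argument with a larger $M$. With $U=0$ and a shifted time origin, the argument also shows that solutions of \eqref{eq:v} which agree at a positive time agree afterwards. This proves uniqueness.
\end{proof}

\subsection{Existence, uniqueness, and non-uniqueness}

\begin{theorem}\label{thm:phi4}
In the setting of Section~\ref{sec:setting2}, let $u_0\in\D'$.
\begin{enumerate}[(i)]
\item If $s>-2/3$, then almost surely \eqref{eq:phi4} has at most one solution on $(0,\infty)$ which has initial value $u_0$ and is bounded in $\C^s$ near $t=0$.
\item If $s\le-2/3$ and $u_0\in\mathring W^{s,\infty}$, then \eqref{eq:phi4} has adapted solutions $\Phi_j$, $j\in\N$, on $(0,\infty)$ which almost surely are pairwise different and satisfy
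\[
\lim_{t\searrow0}\|\Phi_j(t)-u_0\|_{\C^s}=0 .
\]
\end{enumerate}
In particular, every distribution is the initial value of infinitely many adapted global solutions.
\end{theorem}

\begin{proof}
We fix a realization for which \eqref{eq:coeff} and non-explosion hold.

For (i) let $\Psi+Gv$ and $\Psi+Gv'$ be two such solutions, and choose $\theta\in[\frac3{10},\frac13)$ with $-2\theta<s$. The embedding $\C^s\subseteq\C^{-2\theta}$ is compact, so the difference of the solutions tends to zero in $\C^{-2\theta}$. By \eqref{eq:coeff} and \eqref{eq:standard}, $v$ and $v'$ are bounded in $\C^{-2\theta}$ near $t=0$, and $v-v'$ tends to zero in this space. We apply Lemma~\ref{lem:local} with $U=0$, starting from a small time $t_0>0$. With $\tau$ and $C$ independent of $t_0$, this gives
\[
\|v(t)-v'(t)\|_\infty\le C(t-t_0)^{-\theta}\|v(t_0)-v'(t_0)\|_{\C^{-2\theta}},\qquad t\in(t_0,t_0+\tau].
\]
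Letting $t_0\searrow0$ shows that $v=v'$ on $(0,\tau]$, and hence on $(0,\infty)$.

For (ii) note that $(s,\infty)$ is flexible. Theorem~\ref{thm:main} provides pairwise different deterministic solutions $U_j$, $j\in\N$, of \eqref{eq:main} with $U_j(t)\to u_0$ in $\C^s$ and $t^{1/3}\|U_j(t)\|_\infty\to0$. We apply Lemma~\ref{lem:local} with
\[
U=U_j,\qquad\theta=\tfrac3{10},\qquad R_0=-\Psi(0)/G(0)\in\C^{-1/2-\kappa}.
\]
This yields a local solution $v_j=EU_j+R_j$ of \eqref{eq:v}, which extends uniquely to $(0,\infty)$ by non-explosion. The Picard iterates and the continuation up to time $t$ depend measurably on the coefficients on $[0,t]$ only. Hence $\Phi_j=\Psi+Gv_j$ is adapted.

To identify its initial value, write
\[
\Phi_j-U_j=(\Psi+GR_j)+(GE-1)U_j .
\]
By Lemma~\ref{lem:local}(ii), $R_j(t)\to R_0$ in $\C^{-3/5}$. The first summand therefore tends to $\Psi(0)+G(0)R_0=0$ in $\C^{-3/5}$. The second summand is $O(t^{2/5-1/3})$ in $L^\infty$ by \eqref{eq:E}. Thus $\Phi_j(t)\to u_0$ in $\C^s$.

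Finally, suppose that $\Phi_i=\Phi_j$. Then $U_i-U_j=(R_j-R_i)/E$, so for small $t$
\[
\|U_i(t)-U_j(t)\|_\infty\le Ct^{-3/10},\qquad\|U_i(t)^3-U_j(t)^3\|_\infty\le Ct^{-29/30}.
\]
The last bound is integrable, and $U_i$ and $U_j$ have the same initial value. Letting $t_0\searrow0$ in \eqref{eq:mild} therefore gives $\|U_i(t)-U_j(t)\|_\infty\le Ct^{1/30}$. The $L^\infty$ contraction forces $U_i=U_j$, that is, $i=j$.
\end{proof}

\end{document}
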